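\documentclass[a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsrefs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfA}{\mathbf{A}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\dt}{\left.\frac{d}{dt}\right|_{t=0}}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[Prescribed Weingarten curvature]{The non-uniqueness of convex hypersurfaces of prescribed Weingarten curvature}
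\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that for $n\geq 4$ a closed convex hypersurface in $\RR^n$ is not determined by its mean curvature, given as a function of the outer normal. The same holds for every elementary symmetric function of the principal curvatures other than the Gauss curvature. The counterexamples are centrally symmetric, occur for an open set of data, and can be chosen real analytic. This settles the question of uniqueness in the problem of Aleksandrov and Chern.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Minkowski, a smooth convex body $K\subset\RR^n$ with positive curvature is determined up to translation by its Gauss curvature, regarded as a function of the outer normal. The Gauss curvature is the last of the \emph{Weingarten curvatures}
\begin{equation}\label{eq_weingarten}
W_k(K,u)=\sigma_k\big(\kappa_1(u),\ldots,\kappa_{n-1}(u)\big),\qquad 1\leq k\leq n-1.
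\end{equation}
Here $\sigma_k$ is the $k$-th elementary symmetric function and the $\kappa_j(u)$ are the principal curvatures at the boundary point with outer unit normal $u$. If the principal curvatures in \eqref{eq_weingarten} are replaced by the principal radii, then one obtains multiples of the densities of the area measures $S_k(K)$. The theorem of Aleksandrov, Fenchel, and Jessen says that each of these determines $K$ up to translation, see \cite{schneider_book}*{Section 8.1}.

The problem of recovering $K$ from \eqref{eq_weingarten} goes back to Aleksandrov \cite{aleksandrov56} and Chern \cite{chern59}. Guan and Guan \cite{guan_guan02} proved by degree theory that every smooth, positive function which is invariant under a group of rotations or reflections without fixed points is the $k$-th Weingarten curvature of a convex body. For further existence results see Sheng, Trudinger, and Wang \cite{sheng_etal04}. Uniqueness is known for $k=n-1$ and, by a theorem of Aleksandrov, for $n=3$; see \cite{guan_etal16} for a proof of the latter in the class $C^2$. The proof in $\RR^3$ rests on the fact that a $1$-homogeneous solution of a linear, uniformly elliptic equation is linear. Han, Nadirashvili, and Yuan \cite{han_etal03} pointed out that this fails in $\RR^4$. Their equation, however, does not come from a Weingarten curvature. To the best of our knowledge, uniqueness has remained open whenever $n\geq4$ and $k\leq n-2$.

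We show that it fails in every one of these cases.

\begin{theorem*}
Let $n\geq 4$ and $1\leq k\leq n-2$. There is a nonempty open set $\calU$ of positive, even, smooth functions on $S^{n-1}$ such that each $f\in\calU$ is the $k$-th Weingarten curvature of at least three origin-symmetric convex bodies. For a dense set of $f\in\calU$ these bodies are real analytic and pairwise non-congruent.
\end{theorem*}

Thus $W_k$ determines smooth convex bodies with positive curvature up to translation if and only if $k=n-1$ or $n=3$.

Part of our argument can be phrased in the language of Wannerer \cite{wannerer14}, who organized the variation of area measures under Minkowski addition into a module over the Bernig-Fu convolution algebra \cite{bernig_fu06}. Up to a constant, $W_k$ is the density of $S_{n-1-k}$ with respect to $S_{n-1}$. Its linearization is therefore a $2\times 2$ determinant formed from two area measures and their images under the module action. The action of a line segment has square zero. Hence this determinant is a quadratic polynomial in the length of an added segment, and its leading coefficient is the same determinant one dimension lower. Section~\ref{sec_area} contains the pointwise form of these facts. A fine corrugation of $K$ imitates the addition of many short segments. It hardly moves the body, but the quadratic term survives averaging. In this way a large class of elliptic operators can be simulated by the linearization of $W_k$.

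In Section~\ref{sec_balanced} we construct, for each $n\geq4$, an operator in this class with a nontrivial kernel on even functions. In Section~\ref{sec_main} we carry out the corrugations and obtain the following statement.

\begin{theorem*}
Let $n\geq4$ and $1\leq k\leq n-2$. There is a smooth, origin-symmetric convex body with positive curvature at which the linearization of $-\log W_k$, acting on even functions, is invertible and has an even number of positive eigenvalues.
\end{theorem*}

Eigenvalues are counted with algebraic multiplicity. At the ball this number is one, and so the first theorem follows from the second by the degree argument of \cite{guan_guan02}.

Several of our tools are borrowed. Corrugations go back to Nash and Kuiper \cites{nash54,kuiper55}. The averaging in Lemma~\ref{lem_average} is a simple case of the homogenization of non-divergence equations, which we prove with perturbed test functions as in \cite{evans89}. The function in Proposition~\ref{prop_four} is modelled on the example in \cite{han_etal03}, which in turn comes from the cone of Lawson and Osserman \cite{lawson_osserman77}.

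\section{Area measures and Weingarten curvatures}\label{sec_area}

\subsection{Definitions and results from convex geometry}
We fix $n\geq 4$ and $1\leq k\leq n-2$ and put
$$N=n-1,\qquad \ell=N-k\geq1.$$
Even functions and tensor fields on $S^N$ are identified with those on $\PP=S^N/\{\pm1\}$. The round metric is used to identify vectors with covectors and symmetric endomorphisms with quadratic forms. We write $\langle a,W\rangle=\tr(aW)$, so that $a(\xi,\xi)=\langle a,\xi\otimes\xi\rangle$. For a function $w$ on the sphere,
$$A_w=\nabla^2w+wI$$
is the restriction to the tangent space of the Hessian of the $1$-homogeneous extension of $w$. Since $\Delta+N$ is injective on even functions, an even function with $A_w=0$ vanishes.

Let $\calH=\{h\in C^\infty(\PP): A_h>0\}$. This is the set of support functions of smooth, origin-symmetric convex bodies with positive curvature. The eigenvalues of $A_h$ are the principal radii, the area measure $S_j$ has density $\binom Nj^{-1}\sigma_j(A_h)$, and
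$$W_k(h)=\sigma_k(A_h^{-1})=\frac{\sigma_\ell(A_h)}{\sigma_N(A_h)}.$$
For all this we refer to \cite{schneider_book}.

\subsection{The action of segments}
In the module of \cite{wannerer14}, the valuation $\vol_n(\;\cdot\;+M)$ sends an area measure $\Psi$ to $\Psi(\;\cdot\;+M)$. On the density $\sigma_j(A_h)$ the infinitesimal action of $M$ is thus differentiation in the direction $A_{h_M}$. If $M$ is a segment parallel to $\xi$, then $A_{h_M}$ is a multiple of $\xi\otimes\xi$ concentrated on a great sphere. The following operators are a pointwise analog of this action.

For a polynomial $P$ on symmetric $N\times N$ matrices and $\xi\in\RR^N$ we put
$$\partial_\xi P(A)=\dt P(A+t\,\xi\otimes\xi).$$
If $\Xi=(\xi_1,\ldots,\xi_m)$ is a tuple of linearly independent vectors, then we write $\partial_\Xi=\partial_{\xi_1}\cdots\partial_{\xi_m}$ and $|\Xi|=|\xi_1\wedge\cdots\wedge\xi_m|$. The empty tuple is allowed. By $A_E$ we denote the restriction of the quadratic form $A$ to a subspace $E$.

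\begin{lemma}\label{lem_segment}
$\partial_\xi^2\sigma_j=0$. If $m\leq j$ and $E=\Xi^\perp$, then
$$\partial_\Xi\sigma_j(A)=|\Xi|^2\sigma_{j-m}(A_E).$$
\end{lemma}
\begin{proof}
The polynomial $\det(sI+A+\sum_j t_j\,\xi_j\otimes\xi_j)$ is affine in each $t_j$. Expanding it in an orthonormal basis adapted to $E$, we see that the coefficient of $t_1\cdots t_m$ is $|\Xi|^2\det(sI+A_E)$. Now compare powers of $s$.
\end{proof}

\begin{definition}
Let $0\leq m\leq\ell$ and put $P=\partial_\Xi\sigma_N$ and $Q=\partial_\Xi\sigma_\ell$. The symmetric matrix $T_\Xi(A)$ is defined by
$$\langle T_\Xi(A),W\rangle=\dt\big(Q(A)P(A+tW)-P(A)Q(A+tW)\big).$$
\end{definition}

For the empty tuple we obtain the linearization of the Weingarten curvature,
\begin{equation}\label{eq_linearization}
-\dt\log W_k(h+tw)=\frac{\langle T_\emptyset(A_h),A_w\rangle}{\sigma_\ell(A_h)\,\sigma_N(A_h)}.
\end{equation}

\begin{proposition}\label{prop_T}
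Let $A>0$ and $E=\Xi^\perp$.
\begin{enumerate}
\item $T_\Xi(A)$ vanishes on $E^\perp$ and is positive definite on $E$. If $m=\ell$, then it is a positive multiple of $(A_E)^{-1}$, extended by zero.
\item Let $m<\ell$ and suppose that $\xi$ does not lie in the span of $\Xi$. Then there is a matrix $B$, depending polynomially on $A$, $\Xi$, and $\xi$, such that
$$T_\Xi(A+t\,\xi\otimes\xi)=T_\Xi(A)+tB+t^2\,T_{\Xi,\xi}(A).$$
Moreover, $T_\Xi(A+t\,\xi\otimes\xi)(\xi,\xi)$ is positive and independent of $t$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem_segment} we have $P/Q=1/\sigma_k(A_E^{-1})$, where $\dim E=N-m\geq k$. The matrix $T_\Xi(A)$ is $Q^2$ times the gradient of this function. The function has a positive derivative with respect to each eigenvalue of $A_E$, and for $m=\ell$ it equals $\det A_E$. This gives (1).

Lemma~\ref{lem_segment} also yields $P(A+t\,\xi\otimes\xi)=P(A)+t\,\partial_\xi P(A)$, and the same for $Q$. Inserting this into the definition gives the expansion in (2). For $W=\xi\otimes\xi$ we find
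$$(Q+t\,\partial_\xi Q)\,\partial_\xi P-(P+t\,\partial_\xi P)\,\partial_\xi Q=Q\,\partial_\xi P-P\,\partial_\xi Q,$$
which is positive by (1).
\end{proof}

\subsection{Admissible tensor fields}
In what follows, a \emph{field} is a smooth field of positive definite symmetric endomorphisms of the tangent spaces of $\PP$. To a field $a$ we attach the elliptic operator
$$L_aw=\langle a,A_w\rangle .$$

\begin{definition}
A field $a$ is \emph{admissible over} $h\in\calH$ if it is a finite sum
\begin{equation}\label{eq_admissible}
a=c_0\,T_\emptyset(A_h)+\sum_\alpha c_\alpha\,T_{\Xi_\alpha}(A_h)
\end{equation}
of the following kind. The function $c_0$ is smooth and positive. Each $c_\alpha\geq0$ is smooth and has compact support in an open set $U_\alpha\subset\PP$. Each $\Xi_\alpha$ consists of the gradients of $m_\alpha$ smooth functions on $U_\alpha$, where $1\leq m_\alpha\leq \ell$, and these gradients are linearly independent at every point. We call $m_\alpha$ the \emph{length} of the term.
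\end{definition}

For a positive definite matrix $A$ we put
$$\calC(A)=\left\{A^{-1/2}\big((\tr\pi) I-\pi\big)A^{-1/2}:\ \pi>0\right\}.$$
This is an open convex cone of positive definite matrices which does not depend on $k$. An element of $\calC(A)$ is called \emph{normalized} if $\tr\pi=1$.

\begin{lemma}\label{lem_cone}
Let $h\in\calH$. Every field $a$ with $a\in\calC(A_h)$ at all points is admissible over $h$.
\end{lemma}
\begin{proof}
Fix a point of $\PP$ and write $A=A_h$. By Proposition~\ref{prop_T}(1), the matrices $T_\Xi(A)$ of length $\ell$ are, up to positive factors, the matrices $A^{-1/2}\Pi A^{-1/2}$ with $\Pi$ an orthogonal projection of rank $k$. Since $k\leq N-1$, every orthogonal projection of rank $N-1$ is a positive combination of projections of rank $k$. Consequently the convex cone generated by these $T_\Xi(A)$ contains the open set $\calC(A)$.

For small $c>0$ the matrix $a-c\,T_\emptyset(A)$ is therefore an interior point of that cone. Hence it is a combination, with strictly positive coefficients, of finitely many $T_{\Xi_\alpha}(A)$ which span the space of symmetric matrices. Extend the vectors in $\Xi_\alpha$ to gradient fields. The representation then extends to a neighborhood of the point, with smooth positive coefficients. A partition of unity completes the proof.
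\end{proof}

\section{Balanced functions and their equations}\label{sec_balanced}

The aim of this section is to find a field $a\in\calC(A_h)$ for which $L_a$ has a kernel on $\PP$.

\begin{definition}
Let $A>0$, let $W$ be symmetric, and let $\lambda_1,\ldots,\lambda_N$ be the eigenvalues of $M=A^{-1/2}WA^{-1/2}$. The numbers $\tau_j=\sum_{i\neq j}\lambda_i$, that is, the eigenvalues of $(\tr M)I-M$, are the \emph{partial traces} of $W$ relative to $A$. We call $W$ \emph{balanced} relative to $A$ if one partial trace is positive and another one is negative.
\end{definition}

If $a\in\calC(A)$ is normalized, then
\begin{equation}\label{eq_partial}
\langle a,W\rangle=\sum_j\pi_{jj}\,\tau_j,
\end{equation}
where the $\pi_{jj}>0$ are the diagonal entries of $\pi$ in an orthonormal eigenbasis of $M$. They sum to one.

\begin{lemma}\label{lem_select}
Let $h$ and $w$ be smooth functions on an open set $U\subset\PP$. Suppose that $A_h>0$ and that $A_w$ is balanced relative to $A_h$ everywhere in $U$. Then there is a smooth, normalized section $a$ of $\calC(A_h)$ over $U$ with $\langle a,A_w\rangle=0$.
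\end{lemma}
\begin{proof}
At a single point such an $a$ exists by \eqref{eq_partial}. Extend it smoothly and subtract $\langle a,A_w\rangle A_w/|A_w|^2$. Since $A_w\neq0$ and the cone is open, this gives a local solution. Glue the local solutions with a partition of unity and normalize.
\end{proof}

\subsection{Dimension four}

\begin{proposition}\label{prop_four}
For $n=4$ there exist $h\in\calH$ and $w\in C^\infty(\PP)$ such that $A_w$ is everywhere balanced relative to $A_h$.
\end{proposition}
\begin{proof}
We write the points of $S^3\subset\CC^2$ as $(z_1,z_2)=(se^{\ii\phi_1},te^{\ii\phi_2})$, where $s=\cos\vartheta$, $t=\sin\vartheta$, and $0\leq\vartheta\leq\pi/2$.

Let $H$ be obtained from $\max(|\cos\vartheta|,|\sin\vartheta|)$ by convolving with a smooth, even, non-negative approximate identity of width $\varepsilon$ and adding $\varepsilon$. Then $\varrho=H+H''>0$, and $H$ is the support function of a smooth plane convex body. This body is symmetric in both axes and tends to the square $|x|+|y|\leq1$ as $\varepsilon\to0$. Let $(x(\vartheta),y(\vartheta))$ be its boundary point with normal $(s,t)$, so that $y'=\varrho s$. The function $h=H(\vartheta)$ belongs to $\calH$. In the orthonormal frame $(e_\vartheta,e_{\phi_1},e_{\phi_2})$ we have
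$$A_h=\diag(\varrho,\ x/s,\ y/t).$$

Fix a smooth function $r$ with compact support in $(0,1)$ such that
$$0\leq r\leq\tfrac32,\qquad r<1\ \text{ on }[\tfrac1{10},1],\qquad\int_0^1r=1.$$
This is possible because $\frac3{20}+\frac9{10}>1$. For small $\varepsilon$ put $R(\vartheta)=r(y(\vartheta))$ and
$$p(\vartheta)=\int_0^\vartheta R\varrho\, t,\qquad q(\vartheta)=\int_\vartheta^{\pi/2}R\varrho\, s,\qquad G=sp+tq.$$
The functions $p$ and $q$ are non-negative and have no common zero. Since $sp'+tq'=0$, we have $G'=sq-tp$ and $G+G''=-R\varrho$. We define
$$w=G(\vartheta)\cos\Theta,\qquad\Theta=\phi_1+\phi_2.$$
This function is even. Near the circle $z_2=0$ it is a nonzero multiple of $\Real(z_1z_2)/|z_1|$, and in particular it is smooth there. On this circle the only nonzero entries of $A_w$ pair $e_{\phi_1}$ with the $z_2$-plane, while $A_h$ has no such entries. Thus $M=A_h^{-1/2}A_wA_h^{-1/2}$ is nonzero and has trace zero, and so $A_w$ is balanced. The circle $z_1=0$ is treated in the same way.

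For $0<\vartheta<\pi/2$ a computation in polar coordinates gives
$$A_w=\begin{pmatrix}
-R\varrho\cos\Theta&-qs^{-2}\sin\Theta&pt^{-2}\sin\Theta\\
-qs^{-2}\sin\Theta&-tqs^{-2}\cos\Theta&-G(st)^{-1}\cos\Theta\\
pt^{-2}\sin\Theta&-G(st)^{-1}\cos\Theta&-spt^{-2}\cos\Theta
\end{pmatrix}.$$
If $\cos\Theta=0$, then $M$ is again nonzero with trace zero. In general, the lower right $2\times2$ block of $(\tr M)I-M$ has determinant
$$\frac{\cos^2\Theta}{stxy}\Big((Rsx+tq)(Rty+sp)-G^2\Big).$$
Hence it suffices to show that
\begin{equation}\label{eq_ineq}
(Rsx+tq)(Rty+sp)<(sp+tq)^2 .
\end{equation}
This is clear where $R=0$. Consider now the points with $y\in\supp r$. As $\varepsilon\to0$ we have, uniformly on this set,
$$s,t\to2^{-1/2},\qquad x\to1-y,\qquad p\to p_0(y):=\int_0^yr,\qquad q\to1-p_0(y).$$
So \eqref{eq_ineq} holds for small $\varepsilon$ provided that
$$\big(r(y)(1-y)+1-p_0(y)\big)\big(r(y)y+p_0(y)\big)<1\qquad\text{for } 0\leq y\leq 1.$$
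For $y\geq\frac1{10}$ the two factors are non-negative and their sum is $r+1<2$. For $y\leq\frac1{10}$ they are at most $\frac52$ and $\frac3{10}$, respectively. In both cases the product is less than one.
\end{proof}

\subsection{Higher dimensions}

\begin{theorem}\label{thm_kernel}
For every $n\geq4$ there exist $h\in\calH$, a field $a$ with $a\in\calC(A_h)$ everywhere, and a nonzero $w\in C^\infty(\PP)$ such that $L_aw=0$.
\end{theorem}
\begin{proof}
For $n=4$ combine Proposition~\ref{prop_four} and Lemma~\ref{lem_select}. Let $n>4$. We write the points of $\RR^n$ as $(x,y)\in\RR^4\times\RR^{n-4}$ and identify functions on the sphere with their $1$-homogeneous extensions. Eigenvalues of one Hessian relative to another may be computed at any point of a ray and on any complement of the radial direction.

Let $z$ and $w_0$ be the two functions on $\RR^4$ given by Proposition~\ref{prop_four}, with $z$ the support function. We regard them as functions of $(x,y)$ and put $h_0=(z^2+|y|^2)^{1/2}$. For $x\neq0$ the space $\ker dz(x)\oplus\RR^{n-4}$ is a complement of the radial direction. On it the Hessian of $h_0$ is the direct sum of $(z/h_0)D^2z$ and a positive definite form, and the Hessian of $w_0$ is $D^2w_0\oplus0$. Thus $A_{h_0}>0$ and $A_{w_0}$ is balanced relative to $A_{h_0}$. By Lemma~\ref{lem_select} there is a normalized section $a_0$ of $\calC(A_{h_0})$ over $\{x\neq0\}$ with $L_{a_0}w_0=0$. It remains to remove the singularity along $x=0$.

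The function $z^2/2$ is uniformly convex with bounded Hessian. Mollifying it near the origin, we obtain a smooth, even function $Z\geq0$ on $\RR^4$ such that $C^{-1}I\leq D^2Z\leq CI$ and $Z=z^2/2$ for $|x|\geq1$. Put $Z_\delta(x)=\delta^2Z(x/\delta)$. For a function $\varphi$ on $\RR^4$ let $\widehat\varphi(x,y)=|y|\varphi(x/|y|)$. At points with $|y|=1$ its Hessian on $\RR^4\oplus y^\perp$ is
\begin{equation}\label{eq_hat}
D^2\varphi\oplus\big(\varphi-\langle x,\nabla\varphi\rangle\big)I.
\end{equation}
Let $h_\delta=\widehat\varphi$ with $\varphi=(1+2Z_\delta)^{1/2}$. This function agrees with $h_0$ for $|x|\geq\delta|y|$. Consider the tube
$$\Omega=\{(x,y)\in S^N: |x|<r|y|\},\qquad 8\delta<r.$$
By \eqref{eq_hat}, the Hessian of $h_\delta$ over $\Omega$ is $(D^2Z_\delta\oplus I)+O(r^2)$, uniformly in $\delta$. In particular, $h_\delta\in\calH$ if $r$ is small.

Next we construct a barrier. For $|x|\geq1$ homogeneity gives $(D^2Z)^{-1}(\nabla Z,\nabla Z)=2Z$. So we can choose $C_0\geq1$ with $(D^2Z)^{-1}(\nabla Z,\nabla Z)\leq2(C_0+Z)$ on $\RR^4$. Put $\psi=C_0\delta^2+Z_\delta$ and $\Phi=\widehat\varphi$ with $\varphi=\psi^{-1/4}$. Then
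$$\psi^{5/4}D^2\varphi=-\frac14D^2Z_\delta+\frac5{16}\,\frac{\nabla Z_\delta\otimes\nabla Z_\delta}{\psi},\qquad \psi^{5/4}\big(\varphi-\langle x,\nabla\varphi\rangle\big)=O(r^2).$$
Up to errors $O(r^2)$, the eigenvalues of $\psi^{5/4}A_\Phi$ relative to $A_{h_\delta}$ are therefore $-\frac14$ three times, one number in $[-\frac14,\frac38]$, and $n-5$ zeros. Every partial trace is at most $-\frac18+O(r^2)$. We fix $r$ so small that this is at most $-\frac1{16}$. From now on all constants are independent of $\delta$.

Choose a normalized section $a_\delta$ of $\calC(A_{h_\delta})$ over $\PP$ which equals $a_0$ for $|x|\geq2\delta|y|$. By \eqref{eq_partial}, $L_{a_\delta}\Phi<0$ on $\overline\Omega$, and $L_{a_\delta}\Phi\leq-c\,\delta^{-5/2}$ for $|x|\leq2\delta|y|$. Let
$$w_\delta=\chi\Big(\frac{|x|}{\delta|y|}\Big)w_0,$$
where $\chi$ is smooth, vanishes on $[0,1]$, and equals one on $[2,\infty]$. The function $e=L_{a_\delta}w_\delta$ is supported in $\{|x|\leq2\delta|y|\}$. Since normalization bounds $a_\delta$ there, we have $|e|\leq C/\delta$.

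Because $\Phi$ is a positive strict supersolution, $L_{a_\delta}$ obeys the maximum principle on $\Omega$. Hence the problem
$$L_{a_\delta}v=-e\ \text{ in }\Omega,\qquad v=0\ \text{ on }\partial\Omega$$
has a unique solution. It is smooth and even, and $|v|\leq C\delta^{3/2}\Phi$. In the region $r/4<|x|/|y|<r$ we have $L_{a_0}v=0$ and $\Phi\leq C$. By interior estimates, $v=O(\delta^{3/2})$ in $C^2$ on the shell $\Sigma=\{r/2\leq|x|/|y|\leq3r/4\}$.

Let $\zeta$ be a fixed even cutoff function which equals one for $|x|\leq r|y|/2$ and vanishes for $|x|\geq 3r|y|/4$. Put $w=w_\delta+\zeta v$. Then $L_{a_\delta}w$ is supported in $\Sigma$ and tends to zero as $\delta\to 0$, while $A_w\to A_{w_0}\neq0$ on $\Sigma$. Define
$$a=a_\delta-\frac{L_{a_\delta}w}{|A_w|^2}A_w$$
on $\Sigma$ and $a=a_\delta$ elsewhere. For small $\delta$ we have $a\in\calC(A_{h_\delta})$, $w\neq0$, and $L_aw=0$.
\end{proof}

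\section{The number of solutions}\label{sec_main}

\subsection{The main theorem}

\begin{theorem}\label{thm_main}
Let $n\geq4$ and $1\leq k\leq n-2$. There is a nonempty open set $\calU$ of positive functions in $C^\infty(\PP)$ such that for each $f\in\calU$ the equation
\begin{equation}\label{eq_main}
W_k(h)=f
\end{equation}
has at least three solutions $h\in\calH$. For a dense set of $f\in\calU$ the corresponding convex bodies are real analytic and pairwise non-congruent.
\end{theorem}

The proof occupies the rest of the article. We attach a sign to each invertible operator $L_a$, show that corrugations preserve it, and then count the solutions of \eqref{eq_main} with signs.

\subsection{The sign of a field}
Let $a$ be a field and $w\in C(\PP)$. We denote by $G_aw$ the unique strong solution $v$ of
\begin{equation}\label{eq_G}
\big\langle a,\nabla^2v+(2w-v)I\big\rangle=0 .
\end{equation}
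By the maximum principle, $\|G_aw\|_\infty\leq2\|w\|_\infty$. By the Krylov-Safonov estimate \cite{gilbarg_trudinger}*{Corollary 9.24},
\begin{equation}\label{eq_KS}
\|G_aw\|_{C^\gamma}\leq C\|w\|_\infty,
\end{equation}
where $C$ and $\gamma>0$ depend only on $N$ and on the ellipticity constants of $a$. In particular, $G_a$ is compact. Its fixed points form the kernel of $L_a$.

\begin{definition}
A field $a$ is \emph{regular} if $L_a$ is injective on $C^\infty(\PP)$. In this case $\sgn a\in\{\pm1\}$ is the Leray-Schauder degree of $I-G_a$.
\end{definition}

Multiplying $a$ by a positive function does not change $G_a$. The eigenvalues $\mu>1$ of $G_a$ correspond to the positive eigenvalues $2-2/\mu$ of $(\tr a)^{-1}L_a$. Hence $\sgn a=(-1)^\beta$, where $\beta$ is the total algebraic multiplicity of the latter. Along a path of invertible operators $cL_a$, $c>0$, no eigenvalue passes through zero, and the non-real eigenvalues come in conjugate pairs. So $\beta$ may equally well be computed from any $cL_a$. The only positive eigenvalue of $\Delta+N$ on $\PP$ is $N$, and it is simple. Therefore
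\begin{equation}\label{eq_signI}
\sgn I=-1.
\end{equation}

\begin{lemma}\label{lem_stable}
Let $a$ be a regular field and let $a_\nu$ be fields with $C^{-1}I\leq a_\nu\leq CI$. Suppose that for each smooth symmetric tensor $W$ with $\langle a,W\rangle=0$ there are $\psi_\nu\in C^\infty(\PP)$ such that
$$\psi_\nu\to0\qquad\text{and}\qquad\langle a_\nu,W+\nabla^2\psi_\nu\rangle\to0$$
uniformly. Then for large $\nu$ the field $a_\nu$ is regular and $\sgn a_\nu=\sgn a$. This applies in particular if $a_\nu\to a$ uniformly.
\end{lemma}
\begin{proof}
Let $w$ be smooth, $v=G_aw$, and $W=\nabla^2v+(2w-v)I$. The function $v+\psi_\nu$ satisfies equation \eqref{eq_G} for $a_\nu$ up to an error which tends to zero uniformly. By the maximum principle, $G_{a_\nu}w\to G_aw$. Since $\|G_{a_\nu}\|\leq2$, the same holds for all continuous $w$.

Suppose that along a subsequence there are $t_\nu\in[0,1]$ and $w_\nu$ with $\|w_\nu\|_\infty=1$ and
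$$w_\nu=t_\nu G_{a_\nu}w_\nu+(1-t_\nu)G_aw_\nu.$$
By \eqref{eq_KS}, a further subsequence converges uniformly, and its limit is a nonzero fixed point of $G_a$. This is impossible. The lemma follows from the homotopy invariance of the degree.
\end{proof}

\begin{lemma}\label{lem_average}
Let $\theta$ be a smooth function on an open set $U\subset\PP$ with $\xi=\nabla\theta\neq0$. Let $\bfa(x,\tau)$ be a smooth family of fields which is $1$-periodic in $\tau$ and independent of $\tau$ for $x$ outside a compact subset of $U$. Suppose that a regular field $\bar a$ is pointwise a positive multiple of $\bfa$ outside $U$ and of
$$\int_0^1\frac{\bfa(x,\tau)}{\bfa(x,\tau)(\xi,\xi)}\,d\tau$$
in $U$. If $a_\lambda$ are fields with $a_\lambda(x)=\bfa(x,\lambda\theta(x))+O(1/\lambda)$, then for large $\lambda$ the field $a_\lambda$ is regular and $\sgn a_\lambda=\sgn\bar a$.
\end{lemma}
\begin{proof}
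Let $\langle\bar a,W\rangle=0$. For $x\in U$ the right-hand side of
$$\frac{\partial^2\psi}{\partial\tau^2}=-\frac{\langle\bfa,W\rangle}{\bfa(\xi,\xi)}$$
has mean zero in $\tau$. So there is a unique periodic solution $\psi(x,\tau)$ of mean zero. It is smooth, and it vanishes for $x$ outside a compact subset of $U$, since $\langle\bfa,W\rangle=0$ there. The functions $\psi_\lambda(x)=\lambda^{-2}\psi(x,\lambda\theta(x))$ satisfy
$$\nabla^2\psi_\lambda=\frac{\partial^2\psi}{\partial\tau^2}\,\xi\otimes\xi+O(1/\lambda).$$
Hence $\langle a_\lambda,W+\nabla^2\psi_\lambda\rangle=O(1/\lambda)$, and Lemma~\ref{lem_stable} applies.
\end{proof}

\begin{lemma}\label{lem_bothsigns}
If $a$ is not regular, then there are regular fields of either sign arbitrarily close to $a$.
\end{lemma}
\begin{proof}
The operator $L_a$ has index zero. Let $w_1,\ldots,w_d$ and $\psi_1,\ldots,\psi_d$, $d\geq1$, be bases of $V=\ker L_a$ and of the kernel $V'$ of the formal adjoint. For a smooth symmetric tensor $b$ put
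$$M(b)=\left(\int_\PP\psi_i\,\langle b,A_{w_j}\rangle\right)_{i,j=1}^d.$$
The operator $E_av=\langle a,\nabla^2v-vI\rangle$ is an isomorphism from $C^{2,\gamma}$ to $C^\gamma$, and $I-G_a=E_a^{-1}L_a$ on $C^{2,\gamma}$. The derivative of $I-G_{a+sb}$ at $s=0$, restricted to $V$, is thus $E_a^{-1}\langle b,A_{(\cdot)}\rangle$. The cokernel of $I-G_a$ is detected by the functionals $v\mapsto\int\psi_iE_av$. Consequently the Schur complement of $I-G_{a+sb}$, as a map from $V$ to this cokernel, is $sM(b)+O(s^2)$. If $\det M(b)\neq0$, it follows that $a+sb$ is regular for small $s>0$ and
$$\sgn(a+sb)=\pm\sgn\det M(b),$$
where the sign $\pm$ does not depend on $b$. So it is enough to show that $\det M(b)$ takes both signs.

Since $w\mapsto A_w$ is injective, there are points $x_1,\ldots,x_d$ and matrices $B_1,\ldots,B_d$ such that the functionals $w\mapsto\langle B_j,A_w(x_j)\rangle$ are linearly independent on $V$. This is an open condition. By Aronszajn's theorem \cite{aronszajn57}, no nonzero element of $V'$ vanishes on an open set. Moving the points slightly, one after the other, we can therefore arrange that the evaluations at $x_1,\ldots,x_d$ are linearly independent on $V'$. Then
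$$\det M\Big(\sum_j t_jB_j\delta_{x_j}\Big)=c\,t_1\cdots t_d,\qquad c\neq0.$$
Take $t=(\pm1,1,\ldots,1)$ and approximate the point masses by smooth functions.
\end{proof}

\subsection{Corrugations}
The next proposition is the main step. It trades a term of an admissible field for a corrugation of the underlying body.

\begin{proposition}\label{prop_corrugation}
Let $a$ be regular and admissible over $h\in\calH$, and single out a term of length $m\geq1$ in \eqref{eq_admissible}. Then there are $\tilde h\in\calH$ and a regular field $\tilde a$, admissible over $\tilde h$, with $\sgn\tilde a=\sgn a$. The field $\tilde a$ has a representation with the same lengths as that of $a$, except that the chosen term is replaced by one of length $m-1$. (If $m=1$, the new term is absorbed by the term $c_0T_\emptyset$.)
\end{proposition}
\begin{proof}
Write the chosen term as $c\,T_{\Xi,\xi}(A_h)$. Here $\Xi$ has length $m-1$, $\xi=\nabla\theta$, and these vectors are defined on an open set $U$. Let $a'(x,A)$ be the sum of all the other terms with $A_h(x)$ replaced by a variable matrix $A>0$. It is positive definite. When no argument is shown, $a'$, $T_\Xi$, and $T_{\Xi,\xi}$ are evaluated at $A_h$.

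By Lemma~\ref{lem_stable} we may change $c$ slightly in the uniform norm. So we can assume that
\begin{equation}\label{eq_target}
a=a'+b^2\,\frac{a'(\xi,\xi)}{T_\Xi(\xi,\xi)}\,T_{\Xi,\xi}
\end{equation}
for some non-negative $b\in C_c^\infty(U)$. Fix $\eta\in C_c^\infty(U)$ with $0\leq\eta\leq1$ and $\eta=1$ on $\supp b$.

Let $\delta>0$ be small. Rescaling a bump function, we find a smooth, $1$-periodic function $\beta\geq0$ with $\int_0^1\beta=1$ and $\int_0^1\beta^2=1+\delta^{-2}$ which, within one period, is supported in an interval $J$ of length $O(\delta^2)$. Put $\rho=\delta(\beta-1)$. Then $\rho\geq-\delta$, with equality outside $J$, and
\begin{equation}\label{eq_rho}
\int_0^1\rho=0,\qquad\int_J\rho=O(\delta),\qquad\int_J\rho^2=1+O(\delta^2).
\end{equation}
Let $\chi$ be smooth and $1$-periodic with $0\leq\chi\leq1$ and $\chi=1$ on $J$, and assume that its support has length $O(\delta^2)$ per period. For $\varepsilon\geq0$ we define
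\begin{align*}
\bfA(x,\tau)&=A_h(x)+b(x)\rho(\tau)\,\xi\otimes\xi,\\
\bfa(x,\tau)&=\big(1+\varepsilon-\eta(x)\chi(\tau)\big)\,a'(x,\bfA)+\eta(x)\chi(\tau)\,T_\Xi(\bfA).
\end{align*}
For small $\delta$ the matrix $\bfA$ is positive definite. If $\varepsilon>0$, then so is $\bfa$. By Proposition~\ref{prop_T}, $\bfa(\xi,\xi)>0$ in $U$ even for $\varepsilon=0$. Thus for all $\varepsilon\geq0$ we can put
$$\bar a_{\varepsilon,\delta}=a'(\xi,\xi)\int_0^1\frac{\bfa}{\bfa(\xi,\xi)}\,d\tau$$
in $U$. This equals $a'$ outside $\supp\eta$, and we extend it by $a'$ to all of $\PP$.

We claim that $\bar a_{0,\delta}=a+O(\delta)$ uniformly. Let $\varepsilon=0$ and $x\in\supp\eta$. For $\tau\notin J$ we have $\bfA=A_h+O(\delta)$. Hence the integrand is bounded there, and off the support of $\chi$ it equals $a'/a'(\xi,\xi)+O(\delta)$. So the complement of $J$ contributes $a'/a'(\xi,\xi)+O(\delta)$ to the integral. If $b(x)=0$, then the integrand is also bounded on $J$, and the claim follows. If $b(x)\neq0$ and $\tau\in J$, then $\eta\chi=1$, and Proposition~\ref{prop_T}(2) gives
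$$\frac{\bfa}{\bfa(\xi,\xi)}=\frac{T_\Xi+b\rho\,B+b^2\rho^2\,T_{\Xi,\xi}}{T_\Xi(\xi,\xi)}.$$
By \eqref{eq_rho}, the integral of this expression over $J$ is $b^2\,T_{\Xi,\xi}/T_\Xi(\xi,\xi)+O(\delta)$. Comparison with \eqref{eq_target} proves the claim.

For fixed $\delta$ we have $\bar a_{\varepsilon,\delta}\to\bar a_{0,\delta}$ uniformly as $\varepsilon\to0$. By Lemma~\ref{lem_stable} we can therefore fix first $\delta$ and then $\varepsilon>0$ such that $\bar a_{\varepsilon,\delta}$ is regular and has the same sign as $a$.

Now let $\Gamma$ be a periodic function with $\Gamma''=\rho$ and put
$$h_\lambda=h+\lambda^{-2}\,b\,\Gamma(\lambda\theta).$$
Then $A_{h_\lambda}(x)=\bfA(x,\lambda\theta(x))+O(1/\lambda)$, so that $h_\lambda\in\calH$ for large $\lambda$. The field
$$a_\lambda=\big(1+\varepsilon-\eta\,\chi(\lambda\theta)\big)\,a'(x,A_{h_\lambda})+\eta\,\chi(\lambda\theta)\,T_\Xi(A_{h_\lambda})$$
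is admissible over $h_\lambda$, and its terms have the required lengths. Moreover, $a_\lambda(x)=\bfa(x,\lambda\theta(x))+O(1/\lambda)$. By Lemma~\ref{lem_average} we may take $\tilde h=h_\lambda$ and $\tilde a=a_\lambda$ for a sufficiently large $\lambda$.
\end{proof}

\begin{theorem}\label{thm_sign}
There exists $h_*\in\calH$ such that $T_\emptyset(A_{h_*})$ is regular and has sign $+1$.
\end{theorem}
\begin{proof}
Theorem~\ref{thm_kernel} provides $h\in\calH$ and a field in $\calC(A_h)$ which is not regular. Since the cone is open, Lemma~\ref{lem_bothsigns} gives a regular field $a\in\calC(A_h)$ of sign $+1$. It is admissible over $h$ by Lemma~\ref{lem_cone}. Each application of Proposition~\ref{prop_corrugation} lowers the sum of the lengths by one. After finitely many steps we arrive at a regular field of sign $+1$ which has the form $c_0T_\emptyset(A_{h_*})$.
\end{proof}

In view of \eqref{eq_linearization}, this is the second theorem of the introduction.

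\subsection{Proof of Theorem~\ref{thm_main}}
The following estimates are due to Guan and Guan \cite{guan_guan02}. We include the short argument.

\begin{lemma}\label{lem_apriori}
Let $h\in\calH$ solve \eqref{eq_main}. Then $A_h\geq C^{-1}I$ and $\|h\|_{C^{4,\gamma}}\leq C$, where $\gamma\in(0,1)$ is fixed and $C$ depends only on $n$, $k$, $\gamma$, $\min f$, and $\|f\|_{C^3}$. If $f$ is constant, then so is $h$.
\end{lemma}
\begin{proof}
The function $F=(\sigma_N/\sigma_\ell)^{1/k}$ is concave, increasing, and $1$-homogeneous on positive definite matrices. Hence its gradient $\dot F$ satisfies $\tr\dot F\geq F(I)$. Put $A=A_h$ and $g=f^{-1/k}$, so that $F(A)=g$. On the unit sphere we have $\nabla^2\tr A=\Delta A-NA+(\tr A)I$. At a maximum point of $\tr A$, concavity therefore gives
\begin{equation}\label{eq_max}
0\geq\langle\dot F,\nabla^2\tr A\rangle\geq\Delta g-Ng+F(I)\tr A .
\end{equation}
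Thus $A\leq CI$. It follows that $f=\sigma_k(A^{-1})\geq C^{1-k}\|A^{-1}\|$, which bounds $A$ from below. Since $h$ is even, the bound on $\tr A=\Delta h+Nh$ controls $h$ in $C^1$, and so $h$ is bounded in $C^2$. The Evans-Krylov and Schauder estimates \cite{gilbarg_trudinger} give the remaining bounds.

If $f$ is constant, then \eqref{eq_max} shows that $F(I)\tr A\leq NF(A)$ everywhere. By the inequality of arithmetic and geometric means the reverse inequality always holds, with equality only for multiples of $I$. Hence $A$ is a constant multiple of $I$ and $h$ is constant.
\end{proof}

We use the degree theory of Li \cite{li89} for fully nonlinear elliptic operators of second order on a closed manifold. It assigns an integer to such an operator on a bounded open subset of $C^{4,\gamma}$, provided that there is no zero on the boundary. This integer is additive and invariant under homotopies. A zero with invertible linearization contributes $(-1)^\beta$, where $\beta$ is the total algebraic multiplicity of the positive eigenvalues of the linearization.

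\begin{proof}[Proof of Theorem~\ref{thm_main}]
Consider the operator $h\mapsto\log f-\log W_k(h)$ on the set
$$\{h\in C^{4,\gamma}(\PP):\ \|h\|_{C^{4,\gamma}}<C,\ A_h>C^{-1}I\}$$
with $C$ large. By elliptic regularity its zeros are smooth. By \eqref{eq_linearization}, a zero $h$ with invertible linearization contributes $\sgn T_\emptyset(A_h)$ to the degree. Lemma~\ref{lem_apriori} allows us to deform $f$ linearly to a constant. For constant $f$ the only zero is a constant, and there $T_\emptyset(A_h)$ is a multiple of $I$. By \eqref{eq_signI}, the degree is $-1$ for every positive $f\in C^\infty(\PP)$.

Let $h_*$ be as in Theorem~\ref{thm_sign} and put $f_*=W_k(h_*)$. By the inverse function theorem and Lemma~\ref{lem_stable}, for every $f$ close to $f_*$ equation \eqref{eq_main} has a solution with invertible linearization and sign $+1$.

Call $f$ a regular value if the linearization is invertible at every solution of \eqref{eq_main}. This is an open condition in $C^3$, by Lemma~\ref{lem_apriori}. On Sobolev spaces of high order, $W_k$ is a smooth Fredholm map of index zero. So the regular values are dense by the Sard-Smale theorem \cite{smale65}. We conclude that there is a nonempty open set $\calU\subset C^\infty(\PP)$ consisting of regular values close to $f_*$. For $f\in\calU$ the solutions of \eqref{eq_main} are finite in number, their signs add up to $-1$, and one of them has sign $+1$. Hence there are at least three.

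It remains to prove the last assertion. The even polynomials are dense in $\calU$. Given such a polynomial, add to it small nonzero multiples of $n+1$ zonal spherical harmonics with axes $e_1,\ldots,e_n$, and $e_1+\cdots+e_n$, whose degrees are even, distinct, and larger than that of the polynomial. An orthogonal map which preserves the resulting function $f$ preserves each of these harmonics, and so each of the $n+1$ axes. It is therefore $\pm I$. If two origin-symmetric solutions for $f$ are congruent, then they differ by an orthogonal map which preserves $f$, and consequently they coincide. Finally, since $f$ is real analytic, so is every solution of the elliptic equation \eqref{eq_main}, see \cite{morrey58}.
\end{proof}

\begin{remark}
Each of the two known uniqueness theorems shows up at one step of the proof. For the Gauss curvature we have $\ell=0$, and $T_\emptyset(A+t\,\xi\otimes\xi)$ is affine in $t$. There is then no quadratic term for a corrugation to exploit. For $n=3$ and $k=1$ the corrugations work as above. In this case, however, $\calC(A)$ is the cone of all positive definite matrices, and by Aleksandrov's theorem every field on $\PP$ is regular.
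\end{remark}

\begin{bibdiv}
\begin{biblist}

\bib{aleksandrov56}{article}{
  author={Aleksandrov, A. D.},
  title={Uniqueness theorems for surfaces in the large. I},
  language={Russian},
  journal={Vestnik Leningrad. Univ.},
  volume={11},
  date={1956},
  number={19},
  pages={5--17},
}

\bib{aronszajn57}{article}{
  author={Aronszajn, N.},
  title={A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order},
  journal={J. Math. Pures Appl. (9)},
  volume={36},
  date={1957},
  pages={235--249},
}

\bib{bernig_fu06}{article}{
  author={Bernig, A.},
  author={Fu, J. H. G.},
  title={Convolution of convex valuations},
  journal={Geom. Dedicata},
  volume={123},
  date={2006},
  pages={153--169},
}

\bib{chern59}{article}{
  author={Chern, S.-S.},
  title={Integral formulas for hypersurfaces in Euclidean space and their applications to uniqueness theorems},
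  journal={J. Math. Mech.},
  volume={8},
  date={1959},
  pages={947--955},
}

\bib{evans89}{article}{
  author={Evans, L. C.},
  title={The perturbed test function method for viscosity solutions of nonlinear PDE},
  journal={Proc. Roy. Soc. Edinburgh Sect. A},
  volume={111},
  date={1989},
  pages={359--375},
}

\bib{gilbarg_trudinger}{book}{
  author={Gilbarg, D.},
  author={Trudinger, N. S.},
  title={Elliptic partial differential equations of second order},
  edition={2},
  publisher={Springer-Verlag},
  place={Berlin},
  date={1983},
}

\bib{guan_guan02}{article}{
  author={Guan, B.},
  author={Guan, P.},
  title={Convex hypersurfaces of prescribed curvatures},
  journal={Ann. of Math. (2)},
  volume={156},
  date={2002},
  pages={655--673},
}

\bib{guan_etal16}{article}{
  author={Guan, P.},
  author={Wang, Z.},
  author={Zhang, X.},
  title={A proof of Alexandrov's uniqueness theorem for convex surfaces in $\mathbb{R}^3$},
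  journal={Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire},
  volume={33},
  date={2016},
  pages={329--336},
}

\bib{han_etal03}{article}{
  author={Han, Q.},
  author={Nadirashvili, N.},
  author={Yuan, Y.},
  title={Linearity of homogeneous order-one solutions to elliptic equations in dimension three},
  journal={Comm. Pure Appl. Math.},
  volume={56},
  date={2003},
  pages={425--432},
}

\bib{kuiper55}{article}{
  author={Kuiper, N. H.},
  title={On $C^1$-isometric imbeddings. I, II},
  journal={Indag. Math.},
  volume={17},
  date={1955},
  pages={545--556, 683--689},
}

\bib{lawson_osserman77}{article}{
  author={Lawson, H. B.},
  author={Osserman, R.},
  title={Non-existence, non-uniqueness and irregularity of solutions to the minimal surface system},
  journal={Acta Math.},
  volume={139},
  date={1977},
  pages={1--17},
}

\bib{li89}{article}{
  author={Li, Y. Y.},
  title={Degree theory for second order nonlinear elliptic operators and its applications},
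  journal={Comm. Partial Differential Equations},
  volume={14},
  date={1989},
  pages={1541--1578},
}

\bib{morrey58}{article}{
  author={Morrey, C. B.},
  title={On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations. I},
  journal={Amer. J. Math.},
  volume={80},
  date={1958},
  pages={198--218},
}

\bib{nash54}{article}{
  author={Nash, J.},
  title={$C^1$ isometric imbeddings},
  journal={Ann. of Math. (2)},
  volume={60},
  date={1954},
  pages={383--396},
}

\bib{schneider_book}{book}{
  author={Schneider, R.},
  title={Convex bodies: the Brunn-Minkowski theory},
  edition={2},
  publisher={Cambridge University Press},
  place={Cambridge},
  date={2014},
}

\bib{sheng_etal04}{article}{
  author={Sheng, W.},
  author={Trudinger, N. S.},
  author={Wang, X.-J.},
  title={Convex hypersurfaces of prescribed Weingarten curvatures},
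  journal={Comm. Anal. Geom.},
  volume={12},
  date={2004},
  pages={213--232},
}

\bib{smale65}{article}{
  author={Smale, S.},
  title={An infinite dimensional version of Sard's theorem},
  journal={Amer. J. Math.},
  volume={87},
  date={1965},
  pages={861--866},
}

\bib{wannerer14}{article}{
  author={Wannerer, T.},
  title={The module of unitarily invariant area measures},
  journal={J. Differential Geom.},
  volume={96},
  date={2014},
  pages={141--182},
}

\end{biblist}
\end{bibdiv}
\end{document}
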